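\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\area}{{\rm Area}}
\newcommand{\per}{{\rm Per}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}
\title[Neumann eigenvalues of arbitrary planar domains]{Bounds of P\'olya type for the Neumann eigenvalues of arbitrary planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every positive Neumann eigenvalue of a bounded planar domain, with any number of holes, is less than $10/9$ times the bound conjectured by P\'olya. The factor previously known in this generality, due to Kr\"oger, was $2$. The proof combines slicing with oscillation theory for systems of ordinary differential equations. In every dimension, the method also gives P\'olya's inequality up to an explicit perimeter term, the sharp Kr\"oger inequality for Riesz means of order $1/2$, and the Neumann P\'olya conjecture for all cylinders.
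\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Neumann eigenvalues of planar domains}
We call a bounded open set $\Omega$ \emph{regular} if its Neumann Laplacian has discrete spectrum, and we write $0=\mu_0\le\mu_1(\Omega)\le\mu_2(\Omega)\le\cdots$ for the eigenvalues. P\'olya \cite{P1} conjectured that in the plane
\begin{equation}\label{polya}
\mu_k(\Omega)\,\area(\Omega)\le 4\pi k,\qquad k\ge1.
\end{equation}

For the first two eigenvalues the optimal bounds are known. With $\mathbb D$ the unit disk,
\begin{equation}\label{low}
\mu_k(\Omega)\,\area(\Omega)\le k\,\mu_1(\mathbb D)\,\pi\approx3.39\,\pi k,\qquad k=1,2.
\end{equation}
For simply-connected domains this was proved by Szeg\H{o} \cite{Sz} when $k=1$, and by Girouard, Nadirashvili and Polterovich \cite{GNP} when $k=2$. The topological hypothesis was removed by Weinberger \cite{W} and by Bucur and Henrot \cite{BH}, respectively.

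Inequality \eqref{polya} holds for all $k$ on tiling domains \cite{P2,Ke}, disks \cite{FLPS}, annuli \cite{DS}, and certain domains with finitely many small holes \cite{HJLW}. In a very recent preprint, Tang and Wang \cite{TW} prove it for all simply-connected Lipschitz domains. This does not give a bound for domains with holes, because cutting a domain open lowers its Neumann eigenvalues. For an arbitrary domain and $k\ge3$, the best universal constant we are aware of is still the one found by Kr\"oger \cite{Kr} in 1992:
\begin{equation}\label{kroger}
\mu_k(\Omega)\,\area(\Omega)\le 8\pi k.
\end{equation}
Refinements such as \cite{GJL} add lower order terms that depend on the shape of $\Omega$. We close eight ninths of the gap between \eqref{kroger} and \eqref{polya}.

\begin{theorem}\label{main}
Let $\Omega$ be a regular planar domain of any connectivity. Then for every $k\ge1$
\begin{equation}\label{main:bound}
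\mu_k(\Omega)\,\area(\Omega)<\frac{10}{9}\cdot4\pi k\approx4.44\,\pi k.
\end{equation}
\end{theorem}

By Weyl's law, the factor $10/9$ cannot be replaced by a number smaller than $1$.

\begin{remark}
We do not prove \eqref{polya} for multiply-connected domains; see Remark \ref{whynot}. Theorem \ref{main} is weaker than \eqref{low} for $k\le2$, and weaker than \cite{TW} in the simply-connected Lipschitz case. Its proof uses neither of these results.
\end{remark}

\begin{remark}
In the Dirichlet case, Speciel \cite{Sp} recently obtained two thirds of P\'olya's lower bound for arbitrary planar domains by a different method.
\end{remark}

\subsection{Estimates in any dimension}
Let $\Omega\subset\R^d$, $d\ge2$, be regular, of volume $|\Omega|$. Put $N_\Omega(\lambda)=\#\{j\ge0:\mu_j<\lambda\}$, and for $\gamma>-1$ let
$$
L_{\gamma,d}=\int_{|\xi|<1}(1-|\xi|^2)^\gamma\,\frac{d\xi}{(2\pi)^d}=\frac{\Gamma(\gamma+1)}{(4\pi)^{d/2}\,\Gamma(\gamma+1+\frac d2)}.
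$$
P\'olya's conjecture now reads
\begin{equation}\label{polyad}
N_\Omega(\lambda)\ge L_{0,d}\,|\Omega|\,\lambda^{d/2},\qquad\lambda>0.
\end{equation}
Kr\"oger proved it with the extra factor $2/(d+2)$ on the right. We improve this factor, and we also show that \eqref{polyad} can fail by at most a boundary term. Let $\per(\Omega)$ be the De Giorgi perimeter, which never exceeds $\mathcal H^{d-1}(\partial\Omega)$. Let $\theta_d\le1$ be the mean of $\sqrt{1-x_1^2}$ over the unit sphere in $\R^d$.

\begin{theorem}\label{perimeter}
Let $\Omega\subset\R^d$ be regular. Then for all $\lambda>0$
\begin{equation}\label{factor}
N_\Omega(\lambda)\ge\frac{2\,\Gamma(\frac d2+1)}{\sqrt\pi\,\Gamma(\frac{d+3}2)}\;L_{0,d}\,|\Omega|\,\lambda^{d/2}.
\end{equation}
If $\Omega$ has finite perimeter, then also
\begin{equation}\label{per:bound}
N_\Omega(\lambda)\ge L_{0,d}\,|\Omega|\,\lambda^{d/2}-C_d\,\per(\Omega)\,\lambda^{(d-1)/2},
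\end{equation}
where $C_d=\frac{\theta_d}{2\sqrt\pi}\,(L_{1/4,d-1}\,L_{-1/4,d-1})^{1/2}$.
\end{theorem}

For $d=3$ the factor in \eqref{factor} is $3/4$, against Kr\"oger's $2/5$. In the plane $C_2=1/(\sqrt3\,\pi^2)$, so \eqref{per:bound} gives
$$
\mu_k(\Omega)\,\area(\Omega)\le4\pi k+\tfrac34\,\per(\Omega)\sqrt{\mu_k(\Omega)}.
$$
A remainder of order $\lambda^{(d-1)/2}$ is known for smooth domains, with a constant depending on the domain \cite{Se}. For Lipschitz domains, bracketing loses a logarithm (see \cite{NS}).

Our last theorem is sharp. Inequality \eqref{riesz} below is known for $\gamma\ge1$ \cite{Kr,La}. Frank and Larson \cite{FL} extended it to some $\gamma<1$ for convex domains. The case $\gamma=0$ would be P\'olya's conjecture.

\begin{theorem}\label{half}
Let $\Omega\subset\R^d$ be regular. Then for all $\gamma\ge1/2$ and $\lambda>0$
\begin{equation}\label{riesz}
\sum_{j\ge0}(\lambda-\mu_j(\Omega))_+^\gamma\ge L_{\gamma,d}\,|\Omega|\,\lambda^{\gamma+d/2}.
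\end{equation}
\end{theorem}

The constant is optimal by Weyl's law.

\begin{corollary}\label{cyl}
For every regular $\Omega\subset\R^d$ and every $\ell>0$, the cylinder $\Omega\times(0,\ell)$ satisfies the Neumann P\'olya conjecture.
\end{corollary}

This was known for sufficiently thin cylinders over smooth domains \cite{HW}, and when the base itself satisfies the conjecture \cite{La}.

\subsection{Plan of the paper}
Like Kr\"oger, we use plane waves as test functions, but only in $d-1$ of the variables. The remaining variable plays the role of time in a system of ordinary differential equations. This follows the idea of lifting in the dimension, used by Laptev \cite{La} and by Laptev and Weidl \cite{LW}. In sections 2.1 and 2.2 we bound $N_\Omega$ from below by the phase of this system. In section 2.3 we choose a weight on the frequencies and prove Theorem \ref{main}. Two auxiliary lemmas are proved in section 3. Section 4 contains the proofs of Theorems \ref{perimeter} and \ref{half} and of Corollary \ref{cyl}.

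\section{Proof of Theorem \ref{main}}

\subsection{Slicing}\label{slicing}
Sections 2.1 and 2.2 apply in any dimension $d=n+1\ge2$. Since $N_\Omega(\lambda)=N_{\sqrt\lambda\,\Omega}(1)$, it is enough to treat $\lambda=1$. We use complex-valued functions. By the variational principle, $N_\Omega(1)$ is the largest dimension of a subspace of $H^1(\Omega)$ on which
$$
Q(u)=\int_\Omega\bigl(|\nabla u|^2-|u|^2\bigr)
$$
is negative definite.

Write the points of $\R^d$ as $(t,y)\in\R\times\R^n$. After a translation, $\Omega\subset(0,T)\times(0,L)^n$ for some $T$ and all large $L$. Let $\Omega_t=\{y:(t,y)\in\Omega\}$. Fix $0<r<1$ and set
$$
\Xi=\Bigl\{\xi\in\tfrac{2\pi}L\mathbb Z^n:|\xi|\le r\Bigr\},\qquad e_\xi(y)=L^{-n/2}e^{i\xi\cdot y}.
$$
Let $\E\subset L^2((0,L)^n)$ be the finite-dimensional space with orthonormal basis $\{e_\xi\}_{\xi\in\Xi}$. A function $m(\xi)$ acts on $\E$ by $me_\xi=m(\xi)e_\xi$. Define Hermitian operators $A(t)$ and $V(t)$ on $\E$ by
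$$
\langle A(t)f,f\rangle=\int_{\Omega_t}|f|^2\,dy,\qquad
\langle V(t)f,f\rangle=\int_{\Omega_t}\bigl(|f|^2-|\nabla f|^2\bigr)\,dy.
$$
They are bounded and measurable in $t$, and they satisfy $0\le A\le1$ and $V\le1$.

A function $a\in H^1((0,T);\E)$ defines $u\in H^1(\Omega)$ by $u(t,y)=a(t)(y)$, and
\begin{equation}\label{Q}
Q(u)=\int_0^T\bigl(\langle Aa',a'\rangle-\langle Va,a\rangle\bigr)\,dt.
\end{equation}
Since $|e_\xi|^2=L^{-n}$, the weighted traces of $V$ depend only on the volume. Indeed, for $m$ positive and continuous on $\{|\xi|<1\}$,
\begin{equation}\label{trace}
\int_0^T\tr(m^{-1}V)\,dt=\frac{|\Omega|}{L^n}\sum_{\xi\in\Xi}\frac{1-|\xi|^2}{m(\xi)}
\longrightarrow|\Omega|\int_{|\xi|<1}\frac{1-|\xi|^2}{m(\xi)}\,\frac{d\xi}{(2\pi)^n}.
\end{equation}
Here and below, \emph{the limit} means $L\to\infty$ followed by $r\to1$.

\subsection{Counting eigenvalues by a phase}
The positive part of a Hermitian operator $H$ is denoted by $H_+$.

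\begin{lemma}\label{phase}
Let $B(t)$ and $W(t)$, $0\le t\le T$, be bounded measurable families of Hermitian operators on $\E$, with $B$ uniformly positive definite. Let $\ind q$ be the largest dimension of a subspace of $H^1((0,T);\E)$ on which
$$
q(b)=\int_0^T\bigl(\langle Bb',b'\rangle-\langle Wb,b\rangle\bigr)\,dt
$$
is negative definite. Then
$$
\pi\ind q\ge\int_0^T\bigl(\tr W-\tr(W-B^{-1})_+\bigr)\,dt.
$$
\end{lemma}

The proof is given in section \ref{proof:phase}. In the scalar case $B=W=\rho$, $0<\rho\le1$, the lemma gives P\'olya's inequality for densities on an interval, which is a result of Bucur, Martinet and Oudet \cite{BMO}.

\begin{proposition}\label{key}
Let $m(\xi)>0$, and let $M(t)\ge A(t)$ be bounded, measurable and uniformly positive definite. Then
$$
\pi N_\Omega(1)\ge\int_0^T\Bigl(\tr(m^{-1}V)-\tr\bigl(m^{-1/2}(V-mM^{-1}m)\,m^{-1/2}\bigr)_+\Bigr)\,dt.
$$
\end{proposition}

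\begin{proof}
Apply Lemma \ref{phase} with $B=m^{-1/2}Mm^{-1/2}$ and $W=m^{-1/2}Vm^{-1/2}$. Given $b$, let $u$ correspond to $a=m^{-1/2}b$. Then $Q(u)\le q(b)$ by \eqref{Q}. If $q$ is negative definite on a subspace, the map $b\mapsto u$ is therefore injective on it, and $Q$ is negative definite on the image. Hence $N_\Omega(1)\ge\ind q$.
\end{proof}

\subsection{Choice of the weight}
Let $d=2$. We look for a small weight $m$ for which the second term in Proposition \ref{key} vanishes, whatever the slices $\Omega_t$ are. The following inequality, proved in section \ref{proof:interp}, provides one.

\begin{lemma}\label{interp}
Every smooth real $L$-periodic function $f$ satisfies
$$
\int_0^L\bigl(2f^2-f'^2\bigr)_+\,dy\le\int_0^L\Bigl(2f^2-\frac7{10}f'^2+\frac{49}{135}f''^2\Bigr)\,dy.
$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Set
$$
m(\xi)=1-z(\xi),\qquad z(\xi)=\frac7{20}\,\xi^2-\frac{49}{270}\,\xi^4,
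$$
so that $0\le z<1$ on $[-1,1]$. Let $f\in\E$. Applying Lemma \ref{interp} to the real and imaginary parts of $f$ and using Parseval's identity, we get
$$
\langle(V+A)f,f\rangle=\int_{\Omega_t}\bigl(2|f|^2-|f'|^2\bigr)\,dy\le2\langle mf,f\rangle.
$$
Take $M=A+\varepsilon$ with $\varepsilon>0$. Expanding $(m-M)M^{-1}(m-M)\ge0$ gives $mM^{-1}m\ge2m-M$. Hence
$$
V-mM^{-1}m\le V+A-2m+\varepsilon\le\varepsilon.
$$
Letting $\varepsilon\to0$ in Proposition \ref{key}, we obtain $\pi N_\Omega(1)\ge\int_0^T\tr(m^{-1}V)\,dt$. In the limit \eqref{trace} this becomes
\begin{equation}\label{I}
N_\Omega(1)\ge\frac{\area(\Omega)}{\pi^2}\,I,\qquad I=\int_0^1\frac{1-\xi^2}{1-z(\xi)}\,d\xi.
\end{equation}

It remains to estimate $I$. Let $I_j=\int_0^1(1-\xi^2)z^j\,d\xi$. Since $\int_0^1(1-\xi^2)\xi^{2j}\,d\xi=\frac2{(2j+1)(2j+3)}$, we have
$$
I_1=\frac{49}{1350}<0.0363,\qquad I_2=\frac7{1000}-\frac{49}{12150}+\frac{2401}{3608550}>0.00363.
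$$
Thus $I_2>I_1/10$. By the Cauchy--Schwarz inequality,
$$
I=\frac23+\int_0^1(1-\xi^2)\frac z{1-z}\,d\xi\ge\frac23+\frac{I_1^2}{I_1-I_2}>\frac23+\frac{10}9I_1=\frac{859}{1215}.
$$
Now $859/1215>0.7069>9\pi/40$. By \eqref{I} and scaling,
$$
N_\Omega(\lambda)>\frac9{10}\cdot\frac{\lambda\,\area(\Omega)}{4\pi}\qquad\text{for all }\lambda>0.
$$
If $\mu_k>0$, take $\lambda=\mu_k$ and use $N_\Omega(\mu_k)\le k$. If $\mu_k=0$, there is nothing to prove.
\end{proof}

\begin{remark}\label{whynot}
The weight $m=\sqrt{1-\xi^2}$ would give $I=\pi/4$, which is exactly P\'olya's constant. For this weight, however, we can control the second term in Proposition \ref{key} only by the perimeter of the slice. This is the origin of the last term in \eqref{per:bound}.
\end{remark}

\section{Proofs of auxiliary lemmas}

\subsection{Proof of Lemma \ref{phase}}\label{proof:phase}
We use the classical matrix Pr\"ufer angle (see \cite[Chapter 10]{At}) and give the argument in full. For $s\ge0$, let the operators $X(t,s)$ and $Y(t,s)$ solve
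$$
X'=B^{-1}Y,\qquad Y'=(s-W)X,\qquad X(0,s)=1,\quad Y(0,s)=0,
$$
where the prime denotes $\partial_t$. They are continuous in $(t,s)$ and absolutely continuous in $t$.

The operator of the form $q$ is bounded below and has discrete spectrum. Its eigenfunctions with eigenvalue $-s$ are the functions $X(\cdot,s)c$ with $Y(T,s)c=0$. Therefore
\begin{equation}\label{index}
\ind q=\sum_{s>0}\dim\ker Y(T,s),
\end{equation}
and this sum is finite. We also have
\begin{equation}\label{XY}
(X^*Y)'=Y^*B^{-1}Y+X^*(s-W)X,
\end{equation}
so $X^*Y$ is Hermitian.

Put $Z_\pm=X\pm iY$. Then $Z_\pm^*Z_\pm=G:=X^*X+Y^*Y$, and $G$ is invertible by uniqueness for the differential equation. Hence $U=Z_-Z_+^{-1}$ is unitary, and $\dim\ker(U-1)=\dim\ker Y$. Adding the two identities $Z_\pm G^{-1}Z_\pm^*=1$ gives
$$
XG^{-1}X^*=1-\Pi,\qquad\text{where }\Pi=YG^{-1}Y^*.
$$
In particular $0\le\Pi\le1$.

Since $Z_\pm^{-1}=G^{-1}Z_\pm^*$, the logarithmic derivative of $\det U$ is
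$$
\tr G^{-1}(Z_-^*Z_-'-Z_+^*Z_+')=2i\tr G^{-1}\bigl(X^*(W-s)X+Y^*B^{-1}Y\bigr).
$$
Thus $\det U=e^{2i\Phi}$, where
$$
\Phi(t,s)=\int_0^t\tr\bigl((W-s)(1-\Pi)+B^{-1}\Pi\bigr).
$$
Because $0\le\Pi\le1$, we have $\tr\bigl((W-B^{-1})\Pi\bigr)\le\tr(W-B^{-1})_+$. It is therefore enough to prove that $\Phi(T,0)\le\pi\ind q$.

Let $\vartheta_j(s)\in(-2\pi,0]$ be the arguments of the eigenvalues of $U(T,s)$, and set
$$
F(s)=2\Phi(T,s)-\sum_j\vartheta_j(s)\in2\pi\mathbb Z.
$$
Where $\ker Y(T,s)=0$, the function $F$ is continuous, hence locally constant. Near a point where this kernel has dimension $p$, exactly $p$ eigenvalues of $U(T,s)$ are close to $1$. So the two one-sided limits of $F$ at that point differ by at most $2\pi p$.

Next let $s>\sup\|W\|$. By \eqref{XY}, $X^*Y$ is positive definite for $t>0$. For $v=Z_+c\ne0$ we get
$$
\operatorname{Im}\langle Uv,v\rangle=\operatorname{Im}\langle Z_+^*Z_-c,c\rangle=-2\langle X^*Yc,c\rangle<0.
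$$
So the eigenvalues of $U(t,s)$ start at $1$ and lie in the open lower half-plane for $t>0$. The sum of their arguments, taken in $[-\pi,0]$, is then continuous in $t$ and equals $2\Phi(t,s)$. Hence $F(s)=0$ for large $s$.

Together with \eqref{index}, this shows that
$$
2\Phi(T,s)\le F(s)\le2\pi\ind q
$$
for all but finitely many $s>0$. Letting $s\to0$ completes the proof. \qed

\subsection{Proof of Lemma \ref{interp}}\label{proof:interp}
Define $g:\R^2\to\R$ by $g(0,0)=0$ and
$$
g(v,w)=\begin{cases}
vw-\dfrac{v^3}{3w}&\text{if }|v|\le|w|,\\[2mm]
\dfrac23\,w|w|\operatorname{sgn}v&\text{if }|v|\ge|w|.
\end{cases}
$$
In the first region $g_v=w-v^2/w$ and $g_w=v+v^3/(3w^2)$. In the second, $g_v=0$ and $g_w=\frac43|w|\operatorname{sgn}v$. The values and the derivatives agree on $|v|=|w|$, and the derivatives tend to $0$ at the origin. Hence $g\in C^1(\R^2)$, with
$$
w\,g_v=(w^2-v^2)_+,\qquad|g_w|\le\tfrac43\min(|v|,|w|).
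$$

Put $h=\min(\sqrt2\,|f|,|f'|)$. The derivative of $g(\sqrt2f,f')$ equals $\sqrt2\,(f'^2-2f^2)_++g_wf''$, and its integral over a period is zero. Since $(f'^2-2f^2)_+=f'^2-h^2$, it follows that
$$
\int f'^2\le\int h^2+\frac{2\sqrt2}3\int h\,|f''|.
$$
Multiply by $7/10$ and use $\frac{7\sqrt2}{15}\,h|f''|\le\frac3{10}h^2+\frac{49}{135}f''^2$. This gives
$$
\int h^2\ge\frac7{10}\int f'^2-\frac{49}{135}\int f''^2.
$$
The lemma follows, because $(2f^2-f'^2)_+=2f^2-h^2$. \qed

\section{Proofs of Theorems \ref{perimeter} and \ref{half}}
We return to $d=n+1\ge2$ and keep the notation of section \ref{slicing}. As before, we may take $\lambda=1$.

\subsection{The boundary term}
Let $\kappa(\xi)=\sqrt{1-|\xi|^2}$. If $\Omega_t$ has finite perimeter, we write $\partial^*\Omega_t$ for its reduced boundary and $\nu$ for its outer normal.

\begin{lemma}\label{bdry}
Suppose that $\Omega_t$ has finite perimeter. Then for every $c>0$
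$$
\tr\bigl(\kappa^{-1/2}(V(t)-\kappa^2)\kappa^{-1/2}\bigr)_+\le\beta\,\per(\Omega_t),
$$
where
$$
\beta=\sqrt{\frac\pi8}\;\frac1{L^n}\sum_{\xi\in\Xi}\Bigl(c\,\xi_1^2\,\kappa(\xi)^{-3/2}+\frac1{4c}\,\kappa(\xi)^{-1/2}\Bigr).
$$
\end{lemma}

\begin{proof}
For $f\in\E$ and $s\ge0$ let $f_s=e^{-s\kappa}f$. We have $\partial_sf_s=-\kappa f_s$ and $\Delta f_s=(\kappa^2-1)f_s$, and therefore
$$
\partial_s\bigl(|f_s|^2-|\nabla f_s|^2-|\kappa f_s|^2\bigr)=2\operatorname{div}\operatorname{Re}\bigl(\overline{\kappa f_s}\,\nabla f_s\bigr).
$$
Integrate over $s>0$ and $y\in\Omega_t$. Since $\langle\kappa^2f,f\rangle\ge\int_{\Omega_t}|\kappa f|^2$, the Gauss--Green formula gives
\begin{align*}
\langle(V(t)-\kappa^2)f,f\rangle
&\le-2\int_{\partial^*\Omega_t}\int_0^\infty\operatorname{Re}\bigl(\overline{\kappa f_s}\,\partial_\nu f_s\bigr)\,ds\,d\mathcal H^{n-1}\\
&\le\frac12\int_{\partial^*\Omega_t}\int_0^\infty\bigl|\alpha_s\,\partial_\nu f_s-\alpha_s^{-1}\kappa f_s\bigr|^2\,ds\,d\mathcal H^{n-1},
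\end{align*}
where $\alpha_s^2=c/\sqrt s$. Call the last expression $\langle Rf,f\rangle$. As $R\ge0$, the trace in the lemma is at most
$$
\tr(\kappa^{-1}R)=\frac1{2L^n}\sum_{\xi\in\Xi}\frac1\kappa\int_{\partial^*\Omega_t}\int_0^\infty\Bigl(\frac{c\,(\xi\cdot\nu)^2}{\sqrt s}+\frac{\kappa^2\sqrt s}c\Bigr)e^{-2s\kappa}\,ds\,d\mathcal H^{n-1}.
$$
The inner integral equals $\sqrt{\pi/(2\kappa)}\,\bigl(c\,(\xi\cdot\nu)^2+\kappa/(4c)\bigr)$. The set $\Xi$ is invariant under permutations and sign changes of the coordinates, so $(\xi\cdot\nu)^2$ may be replaced by $\xi_1^2$ in the sum. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{perimeter}]
First take $m=1$ and $M=1$ in Proposition \ref{key}. Since $V\le1$, the second term vanishes, and \eqref{trace} gives $\pi N_\Omega(1)\ge L_{1,n}|\Omega|$. This is \eqref{factor}.

Now let $\Omega$ have finite perimeter, with outer normal $\nu_\Omega$, and let $e$ be the direction of the $t$-axis. By the slicing theorem \cite[Theorem 18.11]{Ma}, almost every $\Omega_t$ has finite perimeter, and
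\begin{equation}\label{coarea}
\int_0^T\per(\Omega_t)\,dt=\int_{\partial^*\Omega}\sqrt{1-(\nu_\Omega\cdot e)^2}\;d\mathcal H^{n}.
\end{equation}
Apply Proposition \ref{key} with $m=\kappa$ and $M=1$, together with Lemma \ref{bdry}. In the limit, the first term tends to $L_{1/2,n}|\Omega|=\pi L_{0,d}|\Omega|$.

Since $\partial_{\xi_1}\kappa^{1/2}=-\frac12\xi_1\kappa^{-3/2}$, integration by parts over the unit ball gives $\int\xi_1^2\kappa^{-3/2}=2\int\kappa^{1/2}$. Hence
$$
\beta\longrightarrow\sqrt{\frac\pi8}\,\Bigl(2c\,L_{1/4,n}+\frac1{4c}\,L_{-1/4,n}\Bigr).
$$
Minimizing over $c$, we obtain
$$
N_\Omega(1)\ge L_{0,d}|\Omega|-\frac{(L_{1/4,n}L_{-1/4,n})^{1/2}}{2\sqrt\pi}\int_0^T\per(\Omega_t)\,dt.
$$
The direction $e$ is arbitrary, and the mean of \eqref{coarea} over $e$ is $\theta_d\per(\Omega)$. This proves \eqref{per:bound}. For $d=2$ we have $\theta_2=2/\pi$ and $L_{1/4,1}L_{-1/4,1}=1/(3\pi)$, which gives the stated value of $C_2$.
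\end{proof}

\subsection{Riesz means}
Here we replace Lemma \ref{phase} by the reverse Lieb--Thirring inequality. Let $W$ be a bounded, compactly supported, Hermitian matrix function on $\R$, not necessarily of one sign. Let $-E_0\le-E_1\le\cdots$ be the negative eigenvalues of $-d^2/dt^2-W$ on the line, counted with multiplicity. Then
\begin{equation}\label{reverse}
\sum_j\sqrt{E_j}\ge\frac14\int_\R\tr W\,dt.
\end{equation}
The scalar case goes back to \cite{GGM,Sch}. For smooth matrix potentials, \eqref{reverse} is the first trace formula of Laptev and Weidl \cite[Section 1]{LW} with its nonnegative scattering term dropped.

The general case follows by mollification. The mollified potentials are uniformly bounded and supported in a fixed interval, so the number of negative eigenvalues stays bounded. They converge to $W$ in $L^1$, so each min-max value converges.

\begin{proof}[Proof of Theorem \ref{half}]
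Apply \eqref{reverse} to $W=V$, extended by zero outside $(0,T)$. Let $a\in H^1(\R;\E)$, let $u(t,y)=a(t)(y)$, and let $E>0$. Since $A\le1$, formula \eqref{Q} gives
$$
\int_\Omega\bigl(|\nabla u|^2-(1-E)|u|^2\bigr)\le\int_\R\bigl(\|a'\|^2-\langle Va,a\rangle+E\|a\|^2\bigr)\,dt.
$$
If $E<E_j$, the right-hand side is negative definite on a subspace of dimension $j+1$. As in the proof of Proposition \ref{key}, this implies $\mu_j(\Omega)<1-E$. Hence $1-\mu_j\ge E_j$, and
$$
\sum_j(1-\mu_j)_+^{1/2}\ge\frac14\int_0^T\tr V\,dt.
$$
By \eqref{trace} with $m=1$, the right-hand side tends to $\frac14L_{1,n}|\Omega|=L_{1/2,d}|\Omega|$. This proves \eqref{riesz} for $\gamma=1/2$.

For $\gamma>1/2$ we use the argument of Aizenman and Lieb \cite{AL}. Insert the case $\gamma=1/2$, with $\lambda-s$ in place of $\lambda$, into the identity
$$
(\lambda-\mu)_+^\gamma=\frac{\Gamma(\gamma+1)}{\Gamma(\frac32)\Gamma(\gamma-\frac12)}\int_0^\infty s^{\gamma-3/2}(\lambda-s-\mu)_+^{1/2}\,ds.
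$$
The resulting beta integral equals $L_{\gamma,d}|\Omega|\lambda^{\gamma+d/2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cyl}]
The Neumann eigenvalues of the cylinder are $\mu_j(\Omega)+(\pi p/\ell)^2$ with integers $j,p\ge0$. By Theorem \ref{half},
$$
N_{\Omega\times(0,\ell)}(\lambda)=\sum_j\Bigl\lceil\frac\ell\pi(\lambda-\mu_j)_+^{1/2}\Bigr\rceil\ge\frac\ell\pi\,L_{1/2,d}\,|\Omega|\,\lambda^{(d+1)/2}.
$$
Since $L_{1/2,d}=\pi L_{0,d+1}$, this is \eqref{polyad} in dimension $d+1$.
\end{proof}

\begin{thebibliography}{HJLW}
\bibitem[AL]{AL} M. Aizenman and E. H. Lieb, \emph{On semi-classical bounds for eigenvalues of Schr\"odinger operators}, Phys. Lett. A 66 (1978).
\bibitem[At]{At} F. V. Atkinson, \emph{Discrete and continuous boundary problems}, Academic Press, 1964.
\bibitem[BH]{BH} D. Bucur and A. Henrot, \emph{Maximization of the second non-trivial Neumann eigenvalue}, Acta Math. 222 (2019).
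\bibitem[BMO]{BMO} D. Bucur, E. Martinet and \'E. Oudet, \emph{Maximization of Neumann eigenvalues}, Arch. Ration. Mech. Anal. 247 (2023).
\bibitem[DS]{DS} G. Dai and Y. Sun, \emph{P\'olya's conjecture for Neumann eigenvalues of annuli}, arXiv:2610.05146.
\bibitem[FLPS]{FLPS} N. Filonov, M. Levitin, I. Polterovich and D. A. Sher, \emph{P\'olya's conjecture for Euclidean balls}, Invent. Math. 234 (2023).
\bibitem[FL]{FL} R. L. Frank and S. Larson, \emph{Semiclassical inequalities for Dirichlet and Neumann Laplacians on convex domains}, arXiv:2410.04769.
\bibitem[GJL]{GJL} Z. Gan, R. Jiang and F. Lin, \emph{Improved Berezin--Li--Yau inequality and Kr\"oger inequality and consequences}, arXiv:2507.20330.
\bibitem[GNP]{GNP} A. Girouard, N. Nadirashvili and I. Polterovich, \emph{Maximization of the second positive Neumann eigenvalue for planar domains}, J. Differential Geom. 83 (2009).
\bibitem[GGM]{GGM} V. Glaser, H. Grosse and A. Martin, \emph{Bounds on the number of eigenvalues of the Schr\"odinger operator}, Comm. Math. Phys. 59 (1978).
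\bibitem[HJLW]{HJLW} X. He, R. Jiang, F. Lin and Z. Wang, \emph{New qualitative and quantitative estimates for Neumann eigenvalues toward P\'olya's conjecture}, arXiv:2610.19455.
\bibitem[HW]{HW} X. He and Z. Wang, \emph{P\'olya's conjecture for thin products}, arXiv:2402.12093.
\bibitem[Ke]{Ke} R. Kellner, \emph{On a theorem of P\'olya}, Amer. Math. Monthly 73 (1966).
\bibitem[Kr]{Kr} P. Kr\"oger, \emph{Upper bounds for the Neumann eigenvalues on a bounded domain in Euclidean space}, J. Funct. Anal. 106 (1992).
\bibitem[La]{La} A. Laptev, \emph{Dirichlet and Neumann eigenvalue problems on domains in Euclidean spaces}, J. Funct. Anal. 151 (1997).
\bibitem[LW]{LW} A. Laptev and T. Weidl, \emph{Sharp Lieb--Thirring inequalities in high dimensions}, Acta Math. 184 (2000).
\bibitem[Ma]{Ma} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.
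\bibitem[NS]{NS} Yu. Netrusov and Yu. Safarov, \emph{Weyl asymptotic formula for the Laplacian on domains with rough boundaries}, Comm. Math. Phys. 253 (2005).
\bibitem[P1]{P1} G. P\'olya, \emph{Mathematics and plausible reasoning}, Princeton University Press, 1954.
\bibitem[P2]{P2} G. P\'olya, \emph{On the eigenvalues of vibrating membranes}, Proc. London Math. Soc. 11 (1961).
\bibitem[Sch]{Sch} U.-W. Schmincke, \emph{On Schr\"odinger's factorization method for Sturm--Liouville operators}, Proc. Roy. Soc. Edinburgh Sect. A 80 (1978).
\bibitem[Se]{Se} R. Seeley, \emph{An estimate near the boundary for the spectral function of the Laplace operator}, Amer. J. Math. 102 (1980).
\bibitem[Sp]{Sp} R. Speciel, \emph{Planar Dirichlet eigenvalue bounds from a trace identity}, arXiv:2610.05636.
\bibitem[Sz]{Sz} G. Szeg\H{o}, \emph{Inequalities for certain eigenvalues of a membrane of given area}, J. Rational Mech. Anal. 3 (1954).
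\bibitem[TW]{TW} Q. Tang and Z. Wang, \emph{Strict Neumann P\'olya inequality for simply connected planar Lipschitz domains}, arXiv:2612.14211.
\bibitem[W]{W} H. F. Weinberger, \emph{An isoperimetric inequality for the $N$-dimensional free membrane problem}, J. Rational Mech. Anal. 5 (1956).
\end{thebibliography}
\end{document}
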